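\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\fr}{\mathbf e}
\newcommand{\Pow}{\mathcal P}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sym}{sym}

\title[Lipschitz stability of the viscosity]{The stationary Navier--Stokes equations with concentrated in-flow: Interior determination and Lipschitz stability of the viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{\textbf{Key words}: Inverse problems, Navier--Stokes equations, viscosity, Lipschitz stability, in-flow boundary condition}

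\begin{document}

\begin{abstract}
We consider steady incompressible flow in a bounded three-dimensional domain. The viscosity may be anisotropic, and it is only assumed to be bounded, measurable and uniformly positive.

The paper has a forward part and an inverse part. First, we construct exact solutions at high Reynolds number whose dissipation concentrates at a prescribed interior point. Their boundary values do not depend on the viscosity, and consist of a uniform stream carrying a thin vortex dipole.

Second, we show that the power dissipated by these flows, a single number obtained from boundary measurements, converges after normalization to the viscosity at almost every point. Consequently, the inverse viscosity problem is Lipschitz stable in $L^\infty$, with no a priori smoothness. For scalar viscosities, if the dissipated powers agree up to a factor $e^{\delta}$, then so do the viscosities, almost everywhere. No estimate of this kind holds for the Stokes system.
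\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The steady motion of an incompressible fluid of unit density is governed by the Navier--Stokes equations
\begin{align}\label{EQN:NS}
\left\{\begin{array}{ll}
-\dv(A(x)Du)+u\cdot\nabla u+\nabla\pi=0,\quad \dv u=0 &\quad\hbox{in }\Omega,\\
u=g &\quad\hbox{on }\p\Omega.
\end{array}\right.
\end{align}
Throughout the paper, $\Omega\subset\R^3$ is a bounded connected open set with smooth boundary and outer unit normal $n$. The unknowns are the velocity $u$ and the pressure $\pi$, and $Du=\sym\nabla u$ is the rate of strain. The viscosity $A(x)$ is a symmetric linear map on the space $\mathbb S$ of trace-free symmetric $3\times3$ matrices. An isotropic fluid corresponds to $A=2\mu(x)\mathbf I$ with a scalar function $\mu$.

The inverse viscosity problem asks for $A$ from the velocities and forces on $\p\Omega$. It is the counterpart in fluid mechanics of Calder\'on's conductivity problem. The classical approach takes $g$ small, so that the convective term disappears and \eqref{EQN:NS} reduces to the Stokes system. This gives uniqueness for smooth isotropic viscosities, but the reduced problem is ill-posed. In this paper we keep the convective term and show that it makes the inverse problem stable.

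\subsection{Problem setup: measurable viscosity and power measurements}
Fix $0<c_0\leq c_1$, and write $A[H]:=AH:H$. We call $A$ \emph{admissible} if it is Borel measurable and
$$
c_0|H|^2\leq A(x)[H]\leq c_1|H|^2,\qquad x\in\Omega,\quad H\in\mathbb S .
$$
We extend $A$ by zero outside $\Omega$. By a solution of \eqref{EQN:NS} we mean a weak solution $(u,\pi)\in H^1\times L^2$. Its stress is $\mathbb T=ADu-\pi I$, and the force $\mathbb Tn\in H^{-1/2}(\p\Omega)$ is defined by
$$
\langle\mathbb Tn,v\rangle=\int_\Omega \mathbb T:\nabla v+(u\cdot\nabla u)\cdot v\,dx,\qquad v\in H^1(\Omega).
$$
Taking $v=u-b$ with any constant vector $b$ gives the energy balance
\begin{align}\label{ID:power}
\int_\Omega A[Du]\,dx=\langle\mathbb Tn,g-b\rangle-\frac12\int_{\p\Omega}|g-b|^2\,g\cdot n\,dS .
\end{align}
Hence the dissipated power is a boundary measurement. Since large data may have several solutions, we use the least one:
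$$
\Pow_A(g):=\inf\Big\{\int_\Omega A[Du]\,dx:\ u\hbox{ solves }\eqref{EQN:NS}\Big\},\qquad \inf\emptyset:=+\infty .
$$
The function $\Pow_A$ is determined by the set of Cauchy data $\{(u|_{\p\Omega},\mathbb Tn)\}$. We address the following question.
\begin{center}
{\bf (IP)}\quad\textit{Does a small relative error in $\Pow_A$ force a comparably small error in $A$,\\ uniformly in $\Omega$?}
\end{center}
We show in Section~\ref{sec:intro IP} that it does.

\subsection{Forward problem: solutions with concentrated in-flow}
Fix $x_0\in\Omega$ and an orthonormal frame $\fr=(e_1,e_2,e_3)$. We use the coordinates $x=(y,t)\in\R^2\times\R$ with origin $x_0$ and axes $\fr$. For $k\in\mathbb N$ and $0<\eps<10^{-2}$, set
\begin{align}\label{DEF:U}
U(y,t):=\Big(1+\eps\,\theta_k\big(\tfrac y\eps,t\big)\Big)\Big(e_3+\eps k\,V^\eps\big(\tfrac y\eps\big)\Big),\qquad \nu:=\eps^2|\log\eps|^{-1/6}.
\end{align}
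Here $V^\eps$ is a truncated planar vortex dipole and $\theta_k$ is a scalar transported by it. Both are constructed in Section~\ref{sec:probe}, without reference to $A$. The boundary value
$$
g_{k,\eps}=g^{x_0,\fr}_{k,\eps}:=\nu^{-1}U|_{\p\Omega}
$$
is called a \emph{probe}, and $\mathcal G$ denotes the set of all probes. Each probe is of class $C^{1,1}$, and it equals a constant vector $b$ where $|y|\geq\sqrt\eps$. By \eqref{ID:power}, its power involves the force only on small patches around the points where the line $\{y=0\}$ meets $\p\Omega$.

We measure the oscillation of $A$ near this line by
\begin{align*}
\varpi_A(\eps):=\Big(\int_\R\int_{\R^2}\frac{|A(\eps Y,t)-A(0,t)|^2}{\langle Y\rangle^{6}}\,dYdt\Big)^{1/2}+\sup_{|h|\leq\eps}\|A(0,\cdot+h)-A(0,\cdot)\|_{L^2(\R)},
\end{align*}
where $\langle Y\rangle=(1+|Y|^2)^{1/2}$.

\medskip
\noindent{\bf Assumption 1:} The line $\{y=0\}$ is transversal to $\p\Omega$, and $\varpi_A(\eps)\to0$ as $\eps\to0$.
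\medskip

For any admissible $A$ and any frame, this holds for almost every $x_0$; see Lemma~\ref{lemma:regular}. Our first result says that $\nu^{-1}U$ is close to an exact solution. The error should be compared with $\|\nabla U\|_{L^2(\Omega)}$, which is of order $\eps$.

\begin{theorem}\label{theorem:forward}
Let $A$ be admissible and suppose that Assumption 1 holds. Fix $k\in\mathbb N$ and $K\geq1$. For all sufficiently small $\eps$, the problem \eqref{EQN:NS} with $g=g_{k,\eps}$ has a solution with $\|\nabla(\nu u-U)\|_{L^2(\Omega)}\leq\eps$. Moreover, every solution with $\|\nabla(\nu u-U)\|_{L^2(\Omega)}\leq K\eps$ satisfies
\begin{align}\label{EST:forward}
\|\nabla(\nu u-U)\|^2_{L^2(\Omega)}\leq C\eps^2\big(\varpi_A(\eps)+|\log\eps|^{-1/6}\big),
\end{align}
where $C$ depends only on $\Omega,x_0,\fr,k,K,c_0,c_1$.
\end{theorem}

The form of $U$ draws on several classical ideas. A slender steady flow behaves like an unsteady planar flow, with $t$ in the role of time \cite{Hayes}. For the planar flow we take the Chaplygin--Lamb dipole \cite{MvH}, which has a straight streamline joining two stagnation points. Multiplying a steady flow by a first integral, as in \eqref{DEF:U}, is the substitution of Munk and Prim \cite{MunkPrim}. The gradient of a transported scalar evolves like the wave vector in the short-wave stability theory of \cite{FV,LH}. We place $\theta_k$ on the straight streamline. Then $\nabla\theta_k$ grows as it leaves the first stagnation point, peaks near $t=0$, and decays as it approaches the second. Thus the dissipation concentrates near $x_0$ when $k$ is large.

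The difficulty is to justify this picture. The Reynolds number $\nu^{-1}$ tends to infinity while $\nabla U$ is not small. Since $A$ is only measurable, we cannot differentiate the equation or expand the boundary layers. One would like to apply Gronwall's inequality in $t$, but the pressure carries information upstream, and the stream is tangent to $\p\Omega$ somewhere. In Section~\ref{sec:linear} we prove a pressure estimate that is uniform in the Reynolds number, using a boundary corrector of the type introduced by Kato \cite{Kato}. In Section~\ref{sec:existence} we combine it with a weight that varies logarithmically near the in-flow point. This makes the upstream influence of the pressure negligible.

\subsection{Inverse problems - interior determination and Lipschitz stability}\label{sec:intro IP}
To a frame $\fr$ we associate the unit simple shear
$$
H_\fr:=\tfrac1{\sqrt2}(e_2\otimes e_3+e_3\otimes e_2)\in\mathbb S .
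$$
In the isotropic case $A[H_\fr]=2\mu$. The first result is a pointwise reconstruction formula.

\begin{theorem}[Interior determination]\label{theorem:reconstruction}
There are numbers $\varkappa_{k,\eps}>0$, depending only on $k$, $\eps$ and the diameter of $\Omega$, with the following property. For every admissible $A$, every frame $\fr$, and almost every $x_0\in\Omega$,
\begin{align}\label{ID:reconstruction}
A(x_0)[H_\fr]=\lim_{k\to\infty}\lim_{\eps\to0}\frac{\Pow_A(g^{x_0,\fr}_{k,\eps})}{\varkappa_{k,\eps}} .
\end{align}
\end{theorem}

No subtraction or inversion occurs in \eqref{ID:reconstruction}, so relative errors are not amplified. To state this precisely, define
$$
\mathbf d(A_1,A_2):=\sup_\fr\big\|\log A_1[H_\fr]-\log A_2[H_\fr]\big\|_{L^\infty(\Omega)} .
$$
For isotropic fluids this is $\|\log\mu_1-\log\mu_2\|_{L^\infty(\Omega)}$. The size $|A(x)|$ is always the operator norm.

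\begin{theorem}[Lipschitz stability]\label{theorem:stability}
Let $A_1,A_2$ be admissible and $\delta\geq0$. If
\begin{align}\label{HYP:data}
e^{-\delta}\,\Pow_{A_2}(g)\leq\Pow_{A_1}(g)\leq e^{\delta}\,\Pow_{A_2}(g)
\end{align}
for all $g\in\mathcal G$, then
$$
\mathbf d(A_1,A_2)\leq\delta\qquad\hbox{and}\qquad\|A_1-A_2\|_{L^\infty(\Omega)}\leq\tfrac53\,c_1\delta .
$$
\end{theorem}

A one-sided estimate could hold merely because fast flows depend sensitively on the viscosity. The next result shows that this is not the reason. On a compact class, finitely many probes reproduce the distance $\mathbf d$ from both sides, up to any prescribed tolerance.

\begin{theorem}[Finitely many measurements]\label{theorem:finite}
Let $\mathcal K$ be a set of admissible viscosities that is compact in $L^\infty(\Omega)$, and let $\delta>0$. There are probes $g_1,\dots,g_J$ such that $0<\Pow_A(g_j)<\infty$ for $A\in\mathcal K$, and
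$$
\Big|\,\mathbf d(A_1,A_2)-\max_{1\leq j\leq J}\Big|\log\frac{\Pow_{A_1}(g_j)}{\Pow_{A_2}(g_j)}\Big|\,\Big|\leq\delta\qquad\hbox{for all }A_1,A_2\in\mathcal K .
$$
\end{theorem}

There is also a version in which forces are measured only on an open set $\Gamma\subset\p\Omega$. Let $\mathcal G_\Gamma$ be the set of probes for which $g-b$ is supported in $\Gamma$. Let $\Omega_\Gamma$ be the set of points of $\Omega$ that lie on a line meeting $\p\Omega$ only in $\Gamma$.

\begin{corollary}\label{cor:partial}
If $A_j=2\mu_j\mathbf I$ are admissible and \eqref{HYP:data} holds for all $g\in\mathcal G_\Gamma$, then $\|\log\mu_1-\log\mu_2\|_{L^\infty(\Omega_\Gamma)}\leq\delta$.
\end{corollary}

\begin{remark}
The price of stability is a large Reynolds number. The set $\mathcal G$ is unbounded, and we give no practical bound for the speeds needed in Theorem~\ref{theorem:finite}. We do not claim that \eqref{EQN:NS} has a unique solution for a probe. In Corollary~\ref{cor:partial} the velocity outside $\Gamma$ is the constant $b$, not zero. The construction is specific to three dimensions.
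\end{remark}

Earlier work on the inverse viscosity problem concerns uniqueness for isotropic fluids. In three dimensions, Heck, Li and Wang \cite{HLW} treated smooth viscosities for the Stokes system, and Li and Wang \cite{LW} passed to \eqref{EQN:NS} by linearization; see also \cite{Liu}. The planar problem was solved by Imanuvilov and Yamamoto \cite{IY} and by Lai, Uhlmann and Wang \cite{LUW}. Jia, Wu, Wu and Yang \cite{JWWY} allowed a $C^8$ viscosity on an inclusion in a constant background. A geometric inverse problem for the Navier--Stokes equations is studied in \cite{KOZ}. We know of no published interior stability estimate for a general variable viscosity in \eqref{EQN:NS}. Recent stability results for the related Lam\'e and Kelvin--Voigt models \cite{DD,QFX} are conditional on a priori smoothness bounds.

For Calder\'on's problem, interior stability is logarithmic under smoothness bounds \cite{Alessandrini}, and this is optimal \cite{Mandache}. Piecewise constant conductivities obey a Lipschitz estimate \cite{AV}, but its constant grows exponentially as the partition is refined \cite{Rondi}. A recent preprint \cite{OpenAI} shows that even uniqueness fails for bounded measurable conductivities in three dimensions. On the boundary the situation is much better, since energy can be concentrated at a boundary point. This gives pointwise recovery and Lipschitz stability there \cite{KV,SU,Brown}. Theorems~\ref{theorem:reconstruction} and \ref{theorem:stability} carry this mechanism to the interior. The localized potentials of \cite{Gebauer} are related, but their energy is not controlled along a channel that joins the target to the boundary.

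Nonlinearity is known to help in other elliptic inverse problems. Higher-order linearization gives uniqueness with logarithmic stability \cite{LLLS}, and Lipschitz estimates are available for nonlinear terms that can be read off at the boundary \cite{Choulli,Kian}. The closest work in spirit is that of C\^arstea \cite{Carstea}, who determines a smooth anisotropic conductivity in a regime where a known nonlinear term dominates. The idea of sending a fast inviscid flow through a viscous fluid goes back to Coron's return method in control theory \cite{Coron}.

\subsection{Comparison between the Stokes and the Navier--Stokes models}
Let $\Pow^S_\mu$ denote the dissipated power for the Stokes system with $A=2\mu\mathbf I$. It is the quadratic form of the Dirichlet-to-Neumann map, so \eqref{HYP:data} corresponds to the usual closeness of these maps in the energy norm. It is also the minimum of $\int_\Omega2\mu|Du|^2$ over divergence-free $u$ with boundary value $g$.

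Take $\mu_1=1$ and $\mu_2=1+\mathbf 1_{B_\rho}$, where $B_\rho$ is a small ball about a fixed interior point. Let $u_1$ be the Stokes flow for $\mu_1$. Since $Du_1$ is biharmonic, interior estimates give
$$
\Pow^S_{\mu_1}(g)\leq\Pow^S_{\mu_2}(g)\leq\Pow^S_{\mu_1}(g)+2\int_{B_\rho}|Du_1|^2\,dx\leq(1+C\rho^3)\,\Pow^S_{\mu_1}(g)
$$
for all $g$. Yet $\|\mu_1-\mu_2\|_{L^\infty}=1$. Thus Theorem~\ref{theorem:stability} fails for the Stokes system, with any modulus of continuity and however large the data are. The stability of \eqref{EQN:NS} is an effect of inertia.

The paper proceeds as follows. Section~\ref{sec:probe} constructs the probing flow. Section~\ref{sec:linear} contains the linear estimates for the pressure and the velocity. In Section~\ref{sec:existence} we prove Theorem~\ref{theorem:forward} and compute the power of a probe. The inverse problem is solved in Section~\ref{sec:inverse}. Three auxiliary lemmas are proved in Appendix~\ref{sec:appendix}.

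\section{Preliminaries and analysis of the probing flow}\label{sec:probe}

\subsection{Preliminaries}
We write $\|\cdot\|$ for the norm of $L^2(\Omega)$ and $L$ for the diameter of $\Omega$, so that $|t|<L$ in $\Omega$. Vectors in $\R^2$ are identified with vectors orthogonal to $e_3$. The notation $X\lesssim X'$ means $X\leq CX'$ with $C$ depending at most on $\Omega,x_0,\fr,k,K,c_0,c_1$.

Let $\mathcal V:=\{r\in H^1_0(\Omega;\R^3):\dv r=0\}$. Its elements are extended by zero to $\R^3$, and they satisfy $\|\nabla r\|^2=2\|Dr\|^2$. The map $t\mapsto r(\cdot,t)$ is continuous into $L^2(\R^2)$, so
$$
S(r):=\sup_{t\in\R}\|r(\cdot,t)\|_{L^2(\R^2)}<\infty .
$$
Ladyzhenskaya's inequality $\|f\|^2_{L^4(\R^2)}\leq C\|f\|_{L^2}\|\nabla f\|_{L^2}$ on each slice, and H\"older's inequality, give
\begin{align}\label{EST:S}
\|r\|\lesssim S(r),\qquad\|r\|^2_{L^4(\Omega)}\lesssim S(r)\|\nabla r\|,\qquad\|r\|_{L^{3/2}(B_\rho)}\lesssim\rho\,S(r)
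\end{align}
for every ball $B_\rho$ of radius $\rho$. We refer to \cite{Temam} for these spaces and for the existence of the pressure.

\subsection{The vortex dipole}
Let $a\approx3.83$ be the first positive zero of the Bessel function $J_1$. The function $F(\rho):=J_1(\rho)/\rho$ is smooth and even. It is positive on $(-a,a)$ and has simple zeros at $\pm a$. With $V_\infty:=J_1'(a)/2$, define
$$
\psi(Y):=\left\{\begin{array}{ll}Y_2\,F(|Y|),&|Y|\leq a,\\[2pt] V_\infty Y_2\,(1-a^2|Y|^{-2}),&|Y|>a,\end{array}\right.
\qquad V:=(\p_2\psi,-\p_1\psi).
$$

\begin{lemma}\label{lemma:dipole}
We have $V\in W^{2,\infty}(\R^2)$ and $V\cdot\nabla V+\nabla\Pi=0$, where
$$
\Pi:=\tfrac12\big(V_\infty^2-|V|^2-\psi^2\mathbf 1_{|Y|<a}\big),\qquad|\Pi|\leq C\langle Y\rangle^{-2},\quad|\nabla\Pi|\leq C\langle Y\rangle^{-3}.
$$
The trajectory of $V$ through the origin is $(X(\tau),0)$, where $X'=F(X)$ and $X(0)=0$. Along it,
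\begin{align}\label{ID:axis}
\nabla\psi(X(\tau),0)=F(X(\tau))\,e_2,\qquad0<F(X(\tau))\leq Ce^{-|\tau|/C}.
\end{align}
\end{lemma}

\begin{proof}
On $|Y|=a$ the two expressions for $\psi$ vanish and have the same radial derivative. Hence $\psi\in C^1$, and the jump of its Hessian is a multiple of $Y\otimes Y$. This jump is trace-free, because $-\Delta\psi=\psi\mathbf 1_{|Y|<a}$ is continuous. So $\psi$ is $C^2$ and piecewise smooth, which gives $V\in W^{2,\infty}$.

The Euler equation follows from $V\cdot\nabla V=\frac12\nabla|V|^2-(\Delta\psi)\nabla\psi$, and the decay of $\Pi$ from the formula for $\psi$. On the segment $Y_2=0$, $|Y_1|<a$, we have $\nabla\psi=F(Y_1)e_2$ and $V=F(Y_1)e_1$. Since the zeros $\pm a$ are simple, $X(\tau)\to\pm a$ exponentially as $\tau\to\pm\infty$.
\end{proof}

\subsection{A transported scalar with concentrated gradient}
Fix $\beta,\Theta\in C_c^\infty(-1,1)$ with $\int(\Theta')^2=2$, and put
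$$
w(t):=\int_\R\beta(\tau-t)^2F(X(\tau))^2\,d\tau .
$$
By \eqref{ID:axis}, we may normalize $\beta$ so that
\begin{align}\label{EST:w}
\int_\R w\,dt=1,\qquad0\leq w(t)\leq Ce^{-|t|/C}.
\end{align}

\begin{proposition}\label{prop:theta}
For each $k\in\mathbb N$ there are $\sigma_k>0$ and $\theta_k\in C^\infty(\R^2\times[-L,L])$, vanishing for $Y$ outside a compact subset of $\{|Y|<a\}$, such that
\begin{align}\label{EQN:transport}
\p_t\theta_k+kV\cdot\nabla_Y\theta_k=0 .
\end{align}
Moreover, the $\mathbb S$-valued function $E_k:=\sym\big(k\nabla_YV+e_3\otimes\nabla_Y\theta_k\big)$ satisfies
\begin{align}\label{EST:concentration}
\Big|\,k\sigma_k\int_{\R^2}B[E_k(Y,t)]\,dY-k\,w(kt)\,B[H_\fr]\,\Big|\leq\frac{|B|}{k}
\end{align}
for all $|t|\leq L$ and all symmetric linear maps $B$ on $\mathbb S$.
\end{proposition}

\begin{proof}
{\bf Step 1. Flow coordinates.} The disc $\{|Y|<a\}$ is invariant under the flow of $V$, and $V$ is smooth there. For small $c$, let $\Xi(\cdot,c)$ be the trajectory starting from the point $(0,Y_2)$ near the origin at which $\psi=c$. Then $\p_\tau\Xi=V(\Xi)$ and $\psi(\Xi(\tau,c))=c$. Therefore
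$$
\det(\p_\tau\Xi,\p_c\Xi)=\nabla\psi\cdot\p_c\Xi=1 .
$$
The map $\Xi$ is injective on the compact set $[-kL-1,kL+1]\times\{0\}$. Hence it is an area-preserving diffeomorphism on a neighborhood of this set. Its inverse has the form $Y\mapsto(\tau(Y),\psi(Y))$, with $V\cdot\nabla\tau=1$ and $V\cdot\nabla\psi=0$. For small $\sigma>0$, define
$$
\theta(Y,t):=\beta(\tau(Y)-kt)\,\Theta(\psi(Y)/\sigma)
$$
in this chart, and $\theta:=0$ elsewhere. This function is smooth, has the required support, and solves \eqref{EQN:transport}.

{\bf Step 2. Choice of $\sigma$.} The support of $\theta(\cdot,t)$ has area at most $4\sigma$. On it, \eqref{ID:axis} gives $|\nabla\psi-F(X(\tau))e_2|\leq C_k\sigma$. Since $\nabla V\in L^2(\R^2)$, it follows that
$$
\sym\big(k\nabla_YV+e_3\otimes\nabla_Y\theta\big)=E'+E'',\qquad E':=\frac{\beta(\tau-kt)\,\Theta'(\psi/\sigma)\,F(X(\tau))}{\sqrt2\,\sigma}\,H_\fr,
$$
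with $\|E''(\cdot,t)\|_{L^2(\R^2)}\leq C_k$ uniformly in $\sigma$ and $|t|\leq L$. As $dY=d\tau\,d\psi$,
$$
\int_{\R^2}B[E']\,dY=\sigma^{-1}w(kt)B[H_\fr].
$$
In particular $\|E'(\cdot,t)\|_{L^2(\R^2)}\leq C\sigma^{-1/2}$. So the left side of \eqref{EST:concentration}, with $\sigma$ in place of $\sigma_k$, is at most $C_k\sigma^{1/2}|B|$. It remains to take $\sigma=\sigma_k$ small enough.
\end{proof}

\subsection{The approximate Euler flow}
Fix $\chi\in C_c^\infty(\{|Y|<1\})$ with $0\leq\chi\leq1$ and $\chi=1$ for $|Y|\leq\frac12$. The truncated dipole in \eqref{DEF:U} is
$$
V^\eps:=(\p_2\psi^\eps,-\p_1\psi^\eps),\qquad\psi^\eps:=V_\infty Y_2+\chi(\sqrt\eps\,Y)\,(\psi-V_\infty Y_2).
$$
It equals $V$ for $|Y|\leq\frac12\eps^{-1/2}$, in particular on the support of $\theta_k$. It equals $V_\infty e_1$ for $|Y|\geq\eps^{-1/2}$. Uniformly in $\eps$,
\begin{align}\label{EST:Veps}
|V^\eps|\leq C,\qquad|\nabla V^\eps|+|\nabla^2V^\eps|\leq C\langle Y\rangle^{-3}.
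\end{align}

\begin{proposition}\label{prop:U}
The field $U$ is divergence-free in $\Omega$, and it is constant outside the tube $\mathcal T:=\{x\in\Omega:|y|<\sqrt\eps\}$. It satisfies
\begin{align}\label{EST:U}
|U-e_3|\lesssim\eps,\qquad|\nabla U|+\eps|\nabla^2U|\lesssim\langle y/\eps\rangle^{-3},\qquad\|DU-E_k(y/\eps,t)\|\lesssim\eps^2 .
\end{align}
Moreover, there is a Lipschitz function $P$ such that
\begin{align}\label{EST:R}
R:=U\cdot\nabla U+\nabla P\qquad\hbox{satisfies}\qquad\|R\|\lesssim\eps^3 .
\end{align}
\end{proposition}

\begin{proof}
Write $Y=y/\eps$ and $U_0=e_3+\eps kV^\eps(Y)$. Then $\dv U_0=0$, and $U_0\cdot\nabla=\p_t+kV^\eps\cdot\nabla_Y$ annihilates $\theta_k$ by \eqref{EQN:transport}. Hence $\dv U=0$ and
$$
U\cdot\nabla U=(1+\eps\theta_k)^2\,\eps k^2\,V^\eps\cdot\nabla_YV^\eps .
$$
With $P:=\eps^2k^2\chi(\sqrt\eps\,Y)\Pi(Y)$, we obtain
$$
R=\eps k^2\Big(V^\eps\cdot\nabla_YV^\eps+\nabla_Y\big(\chi(\sqrt\eps\,Y)\Pi\big)\Big)+\eps^2k^2(2\theta_k+\eps\theta_k^2)\,V\cdot\nabla_YV .
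$$
By Lemma~\ref{lemma:dipole}, the first term is supported in $\frac12\leq\sqrt\eps|Y|\leq1$. It is $O(\eps^{5/2})$ on a subset of $\Omega$ of volume $O(\eps)$. The second term is $O(\eps^2)$ on a set of volume $O(\eps^2)$. This proves \eqref{EST:R}.

The first two bounds in \eqref{EST:U} follow from \eqref{EST:Veps}. The third follows from
$$
|DU-E_k|\lesssim\eps\mathbf 1_{|Y|\leq a}+\langle Y\rangle^{-3}\mathbf 1_{|Y|\geq\frac12\eps^{-1/2}} .\qedhere
$$
\end{proof}

\section{Uniform $L^2$ estimates for the linear problem}\label{sec:linear}
In this section we consider $r\in\mathcal V$, $p\in L^2(\Omega)$ and a matrix field $G\in L^2(\Omega)$ such that
\begin{align}\label{EQN:linear}
\p_tr+\nabla p=\dv G\quad\hbox{in }\Omega .
\end{align}
This means that
\begin{align}\label{EQN:linear weak}
\int_\Omega p\,\dv v\,dx=\int_\Omega\p_tr\cdot v+G:\nabla v\,dx,\qquad v\in H^1_0(\Omega;\R^3).
\end{align}
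Later $G$ will contain the viscous stress, so the regularity of $A$ plays no role here. For $0<\ell\leq1$, put
$$
Q_\ell:=\ell^{1/2}\|\nabla r\|+\ell^{-1/2}\|G\| .
$$
The constants in this section are independent of $\ell$.

\subsection{The pressure}
For $q\in L^2(\Omega)$, extended by zero, let $\mathcal Nq:=-(4\pi|x|)^{-1}*q\in H^2_{loc}(\R^3)$ be its Newtonian potential. Define
$$
\|q\|_*:=\|\nabla\mathcal Nq\|_{L^2(\p\Omega)} .
$$
Three bounds for this seminorm are given in Lemma~\ref{lemma:star}.

\begin{proposition}\label{prop:pressure}
Suppose that \eqref{EQN:linear} holds. For every $q\in L^2(\Omega)$ with mean zero and every $0<\ell\leq1$,
$$
\Big|\int_\Omega pq\,dx\Big|\lesssim\|G\|\,\|q\|+Q_\ell\,\|q\|_* .
$$
\end{proposition}

\begin{proof}
Solve $\Delta\phi=q$ in $\Omega$ with $\p_n\phi=0$ on $\p\Omega$. Then $\|\nabla\phi\|_{H^1(\Omega)}\lesssim\|q\|$. Recall Rellich's estimate $\|\nabla f\|_{L^2(\p\Omega)}\lesssim\|\p_nf\|_{L^2(\p\Omega)}$ for harmonic $f\in H^2(\Omega)$; see \cite{JK}. Applied to $f=\phi-\mathcal Nq$, it gives
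$$
\|\nabla\phi\|_{L^2(\p\Omega)}\lesssim\|q\|_* .
$$
The trace of $\nabla\phi$ is tangential. By Lemma~\ref{lemma:corrector} there is a divergence-free field $z$ with the same trace and
$$
\|z\|\lesssim\ell^{1/2}\|q\|_*,\qquad\|\nabla z\|\lesssim\ell^{-1/2}\|q\|_*+\|q\| .
$$
Thus $v:=\nabla\phi-z$ belongs to $H^1_0(\Omega)$ and $\dv v=q$.

The field $\p_tr\in L^2(\R^3)$ is divergence-free in $\R^3$ and vanishes outside $\Omega$. Extending $\phi$ to an element of $H^1(\R^3)$, we get $\int_\Omega\p_tr\cdot\nabla\phi\,dx=0$. Now \eqref{EQN:linear weak} yields
$$
\Big|\int_\Omega pq\,dx\Big|\leq\|\nabla r\|\,\|z\|+\|G\|\big(\|\nabla^2\phi\|+\|\nabla z\|\big),
$$
which proves the claim.
\end{proof}

\subsection{The velocity on cross-sections}
The next estimate replaces the usual $L^\infty_tL^2_y$ bound for a parabolic equation in a cylinder.

\begin{proposition}\label{prop:slice}
If \eqref{EQN:linear} holds, then $S(r)\lesssim Q_\ell$ for every $0<\ell\leq1$.
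\end{proposition}

\begin{proof}
Write $S=S(r)$ and fix $t_0$. Let $m(t)$ be equal to $1$ for $t\leq t_0$, equal to $0$ for $t\geq t_0+\ell$, and affine in between. The function $q:=\dv(mr)=m'r_3$ has mean zero. We have
$$
\|q\|\leq\ell^{-1/2}S,\qquad\|\nabla(mr)\|\leq\|\nabla r\|+\ell^{-1/2}S,\qquad\|q\|_*\lesssim S,
$$
where the last bound is Lemma~\ref{lemma:star}(a). Take $v=mr$ in \eqref{EQN:linear weak}. By Proposition~\ref{prop:pressure},
$$
\frac1{2\ell}\int_{t_0}^{t_0+\ell}\|r(\cdot,t)\|^2_{L^2(\R^2)}\,dt=\int_\Omega\p_tr\cdot mr\,dx=\int_\Omega pq-G:\nabla(mr)\,dx\lesssim Q_\ell^2+Q_\ell S .
$$
For $t_0\leq t\leq t_0+\ell$ we also have $\|r(\cdot,t_0)-r(\cdot,t)\|_{L^2(\R^2)}\leq\ell^{1/2}\|\nabla r\|\leq Q_\ell$. Taking the supremum over $t_0$ gives $S^2\lesssim Q_\ell^2+Q_\ell S$. Since $S$ is finite, the result follows.
\end{proof}

\section{Existence of solutions with concentrated in-flow}\label{sec:existence}
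We look for a solution of \eqref{EQN:NS} with $g=g_{k,\eps}$ in the form $\nu u=U+r$, $\nu^2\pi=P+p$, where $r\in\mathcal V$. Put $W:=U-e_3$. By \eqref{EST:R}, the problem is equivalent to the case $s=1$ of
\begin{align}\label{EQN:r}
\p_tr-\nu\dv(ADr)+\nabla p=-s\big((W+r)\cdot\nabla r+r\cdot\nabla U-\nu\dv(ADU)+R\big).
\end{align}

\subsection{The a priori estimate}

\begin{proposition}\label{prop:apriori}
Suppose that $\{y=0\}$ is transversal to $\p\Omega$, and fix $k$ and $K$. There are $\eps_0,C>0$, depending only on $\Omega,x_0,\fr,k,K,c_0,c_1$, with the following property. If $A$ is admissible, $\eps<\eps_0$, $0\leq s\leq1$, and $r\in\mathcal V$ solves \eqref{EQN:r} with $\|\nabla r\|\leq K\eps$, then
$$
\|\nabla r\|^2\leq C\big(\eps^2\varpi_A(\eps)+\nu\big).
$$
\end{proposition}

\begin{proof}
Write $\varpi=\varpi_A(\eps)$, $S=S(r)$ and $Z:=\|r\|_{L^2(\mathcal T)}$. Let $M$ be a bound for $|\nabla U|$ that is independent of $\eps$. Since $\nu^2=\eps^4|\log\eps|^{-1/3}$, we have $\eps^{4+\alpha}\lesssim\nu^2$ for each fixed $\alpha>0$.

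\smallskip
\noindent{\bf Step 1. A first bound.} Equation \eqref{EQN:r} has the form \eqref{EQN:linear} with
$$
G=\nu ADr+s\big(\nu ADU-r\otimes(W+r)-W\otimes r-\nabla\mathcal NR\big).
$$
By \eqref{EST:S}, Proposition~\ref{prop:U} and Proposition~\ref{prop:slice}, there are $C_1,C_2\geq1$ such that
$$
\|G\|\leq C_1(\eps^3+\eps S),\qquad S\leq C_2\big(\ell^{1/2}K\eps+\ell^{-1/2}\|G\|\big).
$$
We fix $\ell:=(2C_1C_2\eps)^2$, which is at most $1$ for small $\eps$. Then $S\leq C\eps^2+S/2$, and therefore
\begin{align}\label{EST:first}
\|r\|+S+Q_\ell\lesssim\eps^2,\qquad\|G\|\lesssim\eps^3,\qquad\int_\Omega|r|^3\,dx\leq\|r\|\,\|r\|^2_{L^4}\lesssim\eps^5 .
\end{align}

\smallskip
\noindent{\bf Step 2. A weighted energy inequality.} Let $m\in W^{1,\infty}(\Omega)$ satisfy
\begin{align}\label{HYP:m}
0\leq m\leq1,\qquad|\nabla m|\lesssim\eps^{-1/2}.
\end{align}
Testing \eqref{EQN:r} with $mr\in H^1_0(\Omega)$ gives
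\begin{align*}
-\frac12\int\p_tm\,|r|^2+\nu\int mA[Dr]&=\int p\,\dv(mr)-s\int m(r\cdot\nabla U)\cdot r-s\nu\int ADU:\nabla(mr)\\
&\quad+\frac s2\int|r|^2(W+r)\cdot\nabla m-\nu\int ADr:(r\otimes\nabla m)-s\int mR\cdot r ,
\end{align*}
where all integrals are over $\Omega$. By \eqref{EST:first} and Proposition~\ref{prop:U}, the second line is $O(\eps^{9/2})$.

To treat the term with $ADU$, let $A^\sharp(t)$ be the average of $A(0,\cdot)$ over $(t-\eps,t+\eps)$. Then $|A^\sharp|+\eps|\p_tA^\sharp|\lesssim1$. By \eqref{EST:U} and the definition of $\varpi$,
$$
\|(A-A^\sharp)DU\|\lesssim\eps\varpi,\qquad\|\dv(A^\sharp DU)\|\lesssim\eps^{-1}\|\langle y/\eps\rangle^{-3}\|\lesssim1 .
$$
Moreover, $\dv(A^\sharp DU)$ vanishes outside $\mathcal T$, and $\|\nabla(mr)\|\lesssim\eps$. Integrating by parts in the term with $A^\sharp$, we get
$$
\Big|\int ADU:\nabla(mr)\Big|\lesssim\eps^2\varpi+Z .
$$
Altogether,
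\begin{align}\label{EST:energy}
-\frac12\int\p_tm\,|r|^2+\nu\int mA[Dr]\leq M\int_{\mathcal T}m|r|^2+\Big|\int p\,\dv(mr)\Big|+C\big(\nu\eps^2\varpi+\nu Z+\nu^2\big).
\end{align}

\smallskip
\noindent{\bf Step 3. Construction of the weight.} By transversality, $\Omega\cap\{y=0\}$ is a finite union of segments with disjoint closures. For small $\eps$, the set $\Omega\cap\{|y|<2\sqrt\eps\}$ has exactly one component for each segment. Fix a segment $\{0\}\times(t_-,t_+)$. Its component is
$$
\mathcal T'=\{|y|<2\sqrt\eps,\ \ t_-+\gamma_-(y)<t<t_++\gamma_+(y)\},
$$
where $\gamma_\pm$ are smooth near $0$ and $|\gamma_\pm(y)|\leq\Lambda|y|$ for some $\Lambda\geq1$.

Let $B_-$ be a fixed small ball about the in-flow point $x_-=(0,t_-)$, in which $\Omega$ is given by $t>t_-+\gamma_-(y)$. Put $\varsigma(x):=t-t_-+2\Lambda|y|$. In $\Omega\cap B_-$ we have $\varsigma\geq\Lambda|y|$, and hence
\begin{align}\label{EST:sigma}
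\tfrac14|x-x_-|\leq\varsigma(x)\leq3\Lambda|x-x_-| .
\end{align}
Let $d:=\eps^{1/8}$. Define $\eta:=0$ in $\Omega\setminus B_-$, and in $\Omega\cap B_-$ define
$$
\eta:=1\ \hbox{ if }\varsigma\leq d,\qquad\eta:=\frac{\log(\sqrt d/\varsigma)}{\log(1/\sqrt d)}\ \hbox{ if }d\leq\varsigma\leq\sqrt d,\qquad\eta:=0\ \hbox{ if }\varsigma\geq\sqrt d .
$$
For small $\eps$, \eqref{EST:sigma} shows that $\eta\in W^{1,\infty}(\Omega)$ and
\begin{align}\label{EST:eta}
\p_t\eta\leq0,\qquad|\nabla\eta|\lesssim\frac{\mathbf 1_{\{d/(3\Lambda)\leq|x-x_-|\leq4\sqrt d\}}}{|\log\eps|\,|x-x_-|}.
\end{align}
Let $\zeta(t)$ be equal to $1$ for $t\leq t_+-2d$, equal to $0$ for $t\geq t_+-d$, and affine in between. Set
$$
\omega:=\chi\Big(\frac y{2\sqrt\eps}\Big)\zeta(t)\mathbf 1_{\mathcal T'},\qquad h(t):=e^{-2(M+1)(t+L)},\qquad m:=\underbrace{h\eta}_{m_1}+\underbrace{h(1-\eta)\omega}_{m_2}.
$$
Then $\omega\in W^{1,\infty}(\Omega)$ and $\p_t\omega\leq0$ in $\Omega$. Since $m=h\big(1-(1-\eta)(1-\omega)\big)$, the weight $m$ satisfies \eqref{HYP:m}, and
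\begin{align}\label{EST:m}
-\tfrac12\p_tm\geq(M+1)m\ \hbox{ in }\Omega,\qquad m=h\gtrsim1\ \hbox{ on }\mathcal T\cap\mathcal T'\cap\{t\leq t_+-2d\}.
\end{align}

\smallskip
\noindent{\bf Step 4. The pressure term.} We have $\dv(m_1r)=h'\eta r_3+h\,r\cdot\nabla\eta$. The last bound in \eqref{EST:S} gives $\|\eta r\|_{L^{3/2}}\lesssim\sqrt d\,S$. By \eqref{EST:eta}, the support of $\nabla\eta$ is covered by $O(|\log\eps|)$ dyadic shells about $x_-$. On each shell, \eqref{EST:S} bounds the $L^{3/2}$ norm of $r\cdot\nabla\eta$ by $CS/|\log\eps|$. We sum the $\frac32$-th powers and apply Lemma~\ref{lemma:star}(b):
$$
\|\dv(m_1r)\|_*\lesssim\big(\sqrt d+|\log\eps|^{\frac23-1}\big)S\lesssim\eps^2|\log\eps|^{-1/3}.
$$

Since $\sqrt\eps\ll d$, we have $\eta=1$ on $\mathcal T'\cap\{t\leq t_-+d/2\}$. Hence $m_2$ is supported in
$$
\{|y|\leq2\sqrt\eps,\ \ t_-+d/2\leq t\leq t_+-d\}.
$$
This set has volume $O(\eps)$, and by transversality its distance to $\p\Omega$ is $\gtrsim d$. Lemma~\ref{lemma:star}(c) gives
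$$
\|\dv(m_2r)\|_*\lesssim d^{-2}\sqrt\eps\,\|r\|\lesssim\eps^{9/4}.
$$
Finally, $\|\dv(mr)\|=\|r\cdot\nabla m\|\lesssim\eps^{3/2}$. By Proposition~\ref{prop:pressure} and \eqref{EST:first},
\begin{align}\label{EST:pressure term}
\Big|\int p\,\dv(mr)\Big|\lesssim\eps^{9/2}+\eps^4|\log\eps|^{-1/3}\lesssim\nu^2 .
\end{align}

\smallskip
\noindent{\bf Step 5. Conclusion.} Insert \eqref{EST:m} and \eqref{EST:pressure term} in \eqref{EST:energy}. The term with $M$ is absorbed, and we obtain
$$
\int_{\mathcal T\cap\mathcal T'\cap\{t\leq t_+-2d\}}|r|^2\,dx\lesssim\nu\eps^2\varpi+\nu Z+\nu^2 .
$$
The rest of $\mathcal T\cap\mathcal T'$ lies in a slab of width $3d$, so it contributes at most $3dS^2\lesssim\nu^2$. Summing over the segments and applying Young's inequality to $\nu Z$, we find
$$
Z^2\lesssim\nu\eps^2\varpi+\nu^2 .
$$
Now use \eqref{EST:energy} with $m=1$. The pressure term vanishes, and
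$$
\nu\|\nabla r\|^2\lesssim Z^2+\nu\eps^2\varpi+\nu Z+\nu^2\lesssim\nu\eps^2\varpi+\nu^2 .
$$
Division by $\nu$ finishes the proof.
\end{proof}

\subsection{Existence for the nonlinear problem - Proof of Theorem~\ref{theorem:forward}}

\begin{proof}[Proof of Theorem~\ref{theorem:forward}]
The estimate \eqref{EST:forward} is Proposition~\ref{prop:apriori} with $s=1$. For existence, define $\mathcal O:\mathcal V\to\mathcal V'$ by
$$
\langle\mathcal Or,v\rangle=\int_\Omega\p_tr\cdot v+\nu ADr:Dv\,dx .
$$
It is coercive, hence invertible. The map
$$
\mathcal F(r):=\dv\big(r\otimes(W+r)+W\otimes r-\nu ADU\big)+R
$$
is continuous and compact from $\mathcal V$ to $\mathcal V'$, because $\mathcal V$ embeds compactly in $L^4(\Omega)$. A field $r\in\mathcal V$ solves \eqref{EQN:r} for some $p\in L^2(\Omega)$ if and only if $r=-s\,\mathcal O^{-1}\mathcal F(r)$.

Let $\eps_0$ and $C$ be the constants of Proposition~\ref{prop:apriori} for $K=1$. By Assumption 1, all small $\eps$ satisfy
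\begin{align}\label{HYP:small}
\eps<\eps_0,\qquad C\big(\varpi_A(\eps)+|\log\eps|^{-1/6}\big)<1 .
\end{align}
Then for no $s\in[0,1]$ is there a solution on the sphere $\|\nabla r\|=\eps$. By the Leray--Schauder theorem, there is a solution for $s=1$ with $\|\nabla r\|<\eps$.
\end{proof}

\subsection{The power of a probe}
Define
$$
I_k(A):=\int_{-L}^L\int_{\R^2}A(0,t)[E_k(Y,t)]\,dYdt .
$$

\begin{corollary}\label{cor:power}
Suppose that $\{y=0\}$ is transversal to $\p\Omega$, and fix $k$. There are $\lambda_0,C>0$, depending only on $\Omega,x_0,\fr,k,c_0,c_1$, such that the following holds. If $A$ is admissible and $\lambda:=\varpi_A(\eps)+|\log\eps|^{-1/6}\leq\lambda_0$, then
$$
\big|\nu^2\eps^{-2}\,\Pow_A(g_{k,\eps})-I_k(A)\big|\leq C\lambda^{1/2}.
$$
\end{corollary}

\begin{proof}
If $\lambda_0$ is small, then \eqref{HYP:small} holds, so there is a solution $u_0$ with $\|\nabla(\nu u_0-U)\|\leq\eps$. Since $\|\nabla U\|\lesssim\eps$, it satisfies $\nu^2\int A[Du_0]\lesssim\eps^2$.

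In the infimum defining $\Pow_A(g_{k,\eps})$ it suffices to consider solutions $u$ that dissipate no more than $u_0$. For these, $r=\nu u-U$ satisfies $\|\nabla r\|=\sqrt2\|Dr\|\leq K\eps$, with $K$ independent of $\eps$ and $A$. After decreasing $\lambda_0$, Proposition~\ref{prop:apriori} gives $\|\nabla r\|\lesssim\eps\lambda^{1/2}$. Together with \eqref{EST:U} and the substitution $y=\eps Y$, this yields
$$
\nu^2\eps^{-2}\int_\Omega A[Du]\,dx=\int_{-L}^L\int_{\R^2}A(\eps Y,t)[E_k(Y,t)]\,dYdt+O(\lambda^{1/2}).
$$
Since $|E_k|\lesssim\langle Y\rangle^{-3}$, the last integral is $I_k(A)+O(\varpi_A(\eps))$. All error terms are uniform in $u$, so we may take the infimum.
\end{proof}

\section{Inverse problems - Proof of Theorems~\ref{theorem:reconstruction}, \ref{theorem:stability} and \ref{theorem:finite}}\label{sec:inverse}

\subsection{Proof of Theorem~\ref{theorem:reconstruction} - interior determination}
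We say that $(x_0,\fr)$ is \emph{regular} for $A$ if Assumption 1 holds and $t=0$ is a Lebesgue point of $A(0,\cdot)$.

\begin{lemma}\label{lemma:regular}
For every admissible $A$ and every frame $\fr$, the pair $(x_0,\fr)$ is regular for almost every $x_0\in\Omega$.
\end{lemma}

\begin{proof}
Use coordinates with axes $\fr$ and a fixed origin, and write $x_0=(y_0,t_0)$. The line $\{y=y_0\}$ is transversal to $\p\Omega$ exactly when $y_0$ is a regular value of the projection $\p\Omega\ni(y,t)\mapsto y$. By Sard's theorem this holds for almost every $y_0$.

The map $y\mapsto A(y,\cdot)$ is bounded and measurable with values in $L^2(\R)$. By the vector-valued Lebesgue differentiation theorem, almost every $y_0$ satisfies
$$
\lim_{\eps\to0}\int_{|Y|<N}\|A(y_0+\eps Y,\cdot)-A(y_0,\cdot)\|^2_{L^2(\R)}\,dY=0\qquad\hbox{for all }N .
$$
Since $\langle Y\rangle^{-6}$ is integrable, the first term of $\varpi_A(\eps)$ then tends to zero. The second does so by continuity of translations in $L^2(\R)$. Finally, for each $y_0$, almost every $t_0$ is a Lebesgue point of $A(y_0,\cdot)$. The set of exceptional pairs $(y_0,t_0)$ is measurable, so it is null by Fubini's theorem.
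\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:reconstruction}]
Set $\varkappa_{k,\eps}:=\eps^2/(k\sigma_k\nu^2)$, and let $(x_0,\fr)$ be regular for $A$. By Corollary~\ref{cor:power},
$$
\lim_{\eps\to0}\frac{\Pow_A(g_{k,\eps})}{\varkappa_{k,\eps}}=k\sigma_kI_k(A).
$$
Apply \eqref{EST:concentration} with $B=A(0,t)$, which vanishes for $|t|\geq L$. Integration in $t$ gives
\begin{align}\label{EST:Ik}
\Big|\,k\sigma_kI_k(A)-\int_\R k\,w(kt)\,A(0,t)[H_\fr]\,dt\,\Big|\leq\frac{2Lc_1}k .
\end{align}
By \eqref{EST:w}, the kernels $k\,w(kt)$ form an approximate identity, and $w$ has an integrable, even, decreasing majorant. Since $t=0$ is a Lebesgue point, the integral in \eqref{EST:Ik} tends to $A(x_0)[H_\fr]$ as $k\to\infty$. Lemma~\ref{lemma:regular} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem:stability} - Lipschitz stability}

\begin{proof}[Proof of Theorem~\ref{theorem:stability}]
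Fix $\fr$, and let $(x_0,\fr)$ be regular for both $A_1$ and $A_2$. Take $g=g^{x_0,\fr}_{k,\eps}$ in \eqref{HYP:data}, divide by $\varkappa_{k,\eps}$, and pass to the limit in \eqref{ID:reconstruction}. We get
\begin{align}\label{EST:pointwise}
e^{-\delta}A_2(x_0)[H_\fr]\leq A_1(x_0)[H_\fr]\leq e^{\delta}A_2(x_0)[H_\fr].
\end{align}
This holds for almost every $x_0$, so $\mathbf d(A_1,A_2)\leq\delta$.

Outside a single null set, \eqref{EST:pointwise} holds for a countable dense set of frames, and hence for all frames. The numbers $A_j(x_0)[H_\fr]$ lie in $[c_0,c_1]$, so $|(A_1-A_2)(x_0)[H_\fr]|\leq c_1\delta$. The second estimate now follows from Lemma~\ref{lemma:shear}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:partial}]
Let $\Omega_\fr$ be the set of $x_0\in\Omega$ for which the line $x_0+\R e_3$ misses the compact set $\p\Omega\setminus\Gamma$. This condition is open in $(x_0,\fr)$. Therefore $\Omega_\Gamma$ is the union of the sets $\Omega_\fr$ over a countable dense set of frames. If $x_0\in\Omega_\fr$, then $g^{x_0,\fr}_{k,\eps}\in\mathcal G_\Gamma$ for small $\eps$. As above, \eqref{EST:pointwise} holds almost everywhere in $\Omega_\fr$, and $A_j[H_\fr]=2\mu_j$.
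\end{proof}

\subsection{Proof of Theorem~\ref{theorem:finite} - finitely many measurements}

\begin{proof}[Proof of Theorem~\ref{theorem:finite}]
{\bf Step 1. Choice of representatives.} Let $\{A^i\}$ be a countable dense subset of $\mathcal K$. After setting all $A^i$ equal to $c_0\mathbf I$ on a suitable Borel null set, we have $\sup_\Omega|A^i-A^{i'}|=\|A^i-A^{i'}\|_{L^\infty}$ for all $i,i'$. Taking uniform limits assigns an admissible representative to every element of $\mathcal K$. With these representatives, $\mathcal K$ is compact in the supremum norm.

{\bf Step 2. Choice of points.} For $z=(x_0,\fr)$, put
$$
\mathbf d_z(A_1,A_2):=\big|\log A_1(x_0)[H_\fr]-\log A_2(x_0)[H_\fr]\big| .
$$
Let $\mathcal Z$ be the set of $z$ that are regular for all $A^i$ and satisfy $\mathbf d_z(A^i,A^{i'})\leq\mathbf d(A^i,A^{i'})$ for all $i,i'$. For each frame, almost every $x_0$ gives an element of $\mathcal Z$. The functions $\mathbf d_z$ and $\mathbf d$ are continuous on $\mathcal K\times\mathcal K$. It follows that $\mathbf d=\sup_{z\in\mathcal Z}\mathbf d_z$ there. By compactness, there are $z_1,\dots,z_J\in\mathcal Z$ with
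\begin{align}\label{EST:net}
\mathbf d-\delta/2\leq\max_j\mathbf d_{z_j}\leq\mathbf d\qquad\hbox{on }\mathcal K\times\mathcal K .
\end{align}

{\bf Step 3. Choice of probes.} Fix $z_j=(x_0,\fr)$. The maps
$$
A\mapsto\varpi_A(\eps),\qquad A\mapsto\int_\R k\,w(kt)A(0,t)[H_\fr]\,dt-A(x_0)[H_\fr]
$$
are Lipschitz in the supremum norm, uniformly in $\eps$ and $k$. They tend to zero at each $A^i$, as $\eps\to0$ and $k\to\infty$ respectively. Hence they tend to zero uniformly on $\mathcal K$. We first choose $k$ large, using \eqref{EST:Ik}, and then $\eps$ small, using Corollary~\ref{cor:power}. Since $A(x_0)[H_\fr]\geq c_0$, the probe $g_j:=g^{x_0,\fr}_{k,\eps}$ then satisfies
$$
\Big|\log\frac{\Pow_A(g_j)}{\varkappa_{k,\eps}}-\log A(x_0)[H_\fr]\Big|\leq\frac\delta4\qquad\hbox{for all }A\in\mathcal K .
$$
Thus $|\log(\Pow_{A_1}(g_j)/\Pow_{A_2}(g_j))|$ differs from $\mathbf d_{z_j}(A_1,A_2)$ by at most $\delta/2$. With \eqref{EST:net}, this proves the theorem.
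\end{proof}

\begin{remark}
Suppose that $\mathcal K$ consists of isotropic viscosities that are constant on each cell of a given finite measurable partition. Then Step 2 needs only one point in each cell of positive measure. So one measurement per unknown suffices, for every tolerance $\delta$ and whatever the sizes and depths of the cells.
\end{remark}

\appendix
\section{Estimates}\label{sec:appendix}

\subsection{A boundary corrector}
The following is a version of Kato's corrector \cite{Kato} for rough boundary values.

\begin{lemma}\label{lemma:corrector}
Let $f\in H^{1/2}(\p\Omega;\R^3)$ with $f\cdot n=0$, and let $0<\ell\leq1$. There is $z\in H^1(\Omega;\R^3)$ with $\dv z=0$, $z|_{\p\Omega}=f$, and
$$
\|z\|\leq C\ell^{1/2}\|f\|_{L^2(\p\Omega)},\qquad\|\nabla z\|\leq C\big(\ell^{-1/2}\|f\|_{L^2(\p\Omega)}+\|f\|_{H^{1/2}(\p\Omega)}\big),
$$
where $C$ depends only on $\Omega$.
\end{lemma}

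\begin{proof}
By a partition of unity, we may assume that $f$ is supported in a fixed compact part of a chart where $\Omega=\{x_3>\gamma(x')\}$, in suitable Cartesian coordinates. Tangency means that $f=(f',f'\cdot\nabla\gamma)$, and we regard $f'$ as a function of $x'\in\R^2$. Define an $\R^2$-valued function $\Psi(x',s)$, $s>0$, by its Fourier transform in $x'$:
$$
\widehat\Psi(\xi,s)=s\,e^{-s\kappa(\xi)}\widehat{f'}(\xi),\qquad\kappa(\xi):=(\ell^{-2}+|\xi|^2)^{1/2}.
$$
Then $\Psi=0$ and $\p_s\Psi=f'$ at $s=0$. Since $\kappa\geq\max\{1,|\xi|\}$, Plancherel's theorem gives
$$
\|\Psi\|^2_{H^1}\leq C\int\kappa^{-1}|\widehat{f'}|^2\leq C\ell\|f'\|^2_{L^2},\qquad
\|\Psi\|^2_{H^2}\leq C\int\kappa\,|\widehat{f'}|^2\leq C\big(\ell^{-1}\|f'\|^2_{L^2}+\|f'\|^2_{H^{1/2}}\big).
$$
Let $\chi_0$ be a fixed smooth cutoff, supported in the chart and equal to $1$ near the support of $f$. Set
$$
\Phi(x):=\chi_0(x)\Psi(x',x_3-\gamma(x')),\qquad z:=(\p_3\Phi,-\dv_{x'}\Phi).
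$$
Then $\dv z=0$, the trace of $z$ is $(f',f'\cdot\nabla\gamma)$, and the bounds follow from those for $\Psi$.
\end{proof}

\subsection{Estimates of the Newtonian potential}

\begin{lemma}\label{lemma:star}
Let $q\in L^2(\Omega)$. With $C$ depending only on $\Omega$:
\begin{itemize}
\item[(a)] $\|q\|_*\leq C\int_\R\|q(\cdot,t)\|_{L^2(\R^2)}\,dt$.
\item[(b)] $\|q\|_*\leq C\|q\|_{L^{3/2}(\Omega)}$.
\item[(c)] If $q=\dv v$, where $v\in H^1_0(\Omega)$ is supported at distance at least $d$ from $\p\Omega$, then $\|q\|_*\leq Cd^{-2}\|v\|_{L^1(\Omega)}$.
\end{itemize}
\end{lemma}

\begin{proof}
Note that $\p\Omega\cap B_\rho$ has area at most $C\rho^2$ for every ball of radius $\rho$.

(a) Both sides are continuous on $L^2(\Omega)$, so we may take $q\in C_c^\infty(\Omega)$. The Fourier transform in $y$ of $-(4\pi|x|)^{-1}$ is $-e^{-|t||\xi|}/(2|\xi|)$. Hence
$$
\nabla\mathcal Nq(y,t)=\int_\R\Big(e^{-|t-t'|\sqrt{-\Delta_y}}\,T_{\operatorname{sgn}(t-t')}\,q(\cdot,t')\Big)(y)\,dt',
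$$
where $T_\pm$ are the Fourier multipliers $\frac12(-i\xi/|\xi|,\pm1)$. They are bounded on $L^2(\R^2)$.

We use Carleson's embedding theorem \cite[Chapter II, \S2]{Stein}. It states that if a measure $\mathfrak m$ on an open half-space of $\R^3$ satisfies $\mathfrak m(B_\rho)\leq C\rho^2$ for all balls centered on the boundary plane, then the Poisson extension is bounded from $L^2(\R^2)$ to $L^2(\mathfrak m)$. For each $t'$, apply it to the surface measure of $\p\Omega$ in $\{t>t'\}$ and in $\{t<t'\}$. The integrand above then has $L^2(\p\Omega\setminus\{t=t'\})$ norm at most $C\|q(\cdot,t')\|_{L^2(\R^2)}$, uniformly in $t'$. Minkowski's inequality gives (a).

(b) The Calder\'on--Zygmund inequality gives $\|\nabla\mathcal Nq\|_{W^{1,3/2}(\Omega)}\leq C\|q\|_{L^{3/2}(\Omega)}$. In three dimensions, the trace maps $W^{1,3/2}(\Omega)$ boundedly into $L^2(\p\Omega)$.

(c) For $x\in\p\Omega$, integration by parts gives $|\nabla\mathcal Nq(x)|\leq C\int|x-x'|^{-3}|v(x')|\,dx'$. For $x'$ in the support of $v$, a dyadic decomposition gives $\int_{\p\Omega}|x-x'|^{-6}\,dS_x\leq Cd^{-4}$. Minkowski's inequality gives (c).
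\end{proof}

\subsection{Simple shears control the tensor}

\begin{lemma}\label{lemma:shear}
Every symmetric linear map $B$ on $\mathbb S$ satisfies $|B|\leq\frac53\max_\fr|B[H_\fr]|$.
\end{lemma}

\begin{proof}
Let $H\in\mathbb S$ with $|H|=1$, and choose an orthonormal basis in which $H$ is diagonal. The diagonal elements of $\mathbb S$ form a plane. It contains
$$
H_1=\tfrac1{\sqrt2}\operatorname{diag}(1,-1,0),\qquad H_2=\tfrac1{\sqrt2}\operatorname{diag}(0,1,-1),\qquad H_3=\tfrac1{\sqrt2}\operatorname{diag}(-1,0,1).
$$
Each $H_j$ has the form $H_\fr$, since it has the same eigenvalues. Their polar angles $\varphi_j$ in the plane differ by $2\pi/3$. If $H$ has polar angle $\varphi$, then $B[H]$ is a linear combination of $1$, $\cos2\varphi$ and $\sin2\varphi$. Trigonometric interpolation gives
$$
B[H]=\sum_{j=1}^3\frac{1+2\cos2(\varphi-\varphi_j)}3\,B[H_j].
$$
The three coefficients have sum $1$. At most one is negative, and it is at least $-\frac13$. So their absolute values have sum at most $\frac53$. As $B$ is symmetric, $|B|=\max_{|H|=1}|B[H]|$, and the lemma follows.
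\end{proof}

\begin{thebibliography}{99}

\bibitem{Alessandrini} G. Alessandrini. Stable determination of conductivity by boundary measurements. {\em Appl. Anal.}, 27:153--172, 1988.

\bibitem{AV} G. Alessandrini and S. Vessella. Lipschitz stability for the inverse conductivity problem. {\em Adv. in Appl. Math.}, 35:207--241, 2005.

\bibitem{Brown} R. M. Brown. Recovering the conductivity at the boundary from the Dirichlet to Neumann map: a pointwise result. {\em J. Inverse Ill-Posed Probl.}, 9:567--574, 2001.

\bibitem{Carstea} C. I. C\^arstea. Prescribed nonlinearity helps in an anisotropic Calder\'on-type problem. arXiv:2406.14970.

\bibitem{Choulli} M. Choulli. Stable determination of the nonlinear term in a quasilinear elliptic equation by boundary measurements. arXiv:2205.16000.

\bibitem{Coron} J.-M. Coron. On the controllability of the 2-D incompressible Navier--Stokes equations with the Navier slip boundary conditions. {\em ESAIM Control Optim. Calc. Var.}, 1:35--75, 1996.

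\bibitem{DD} H. Diao and U. Durdiev. Sharp stability for the Lam\'e parameters in three-dimensional isotropic elasticity. arXiv:2610.24053.

\bibitem{FV} S. Friedlander and M. M. Vishik. Instability criteria for the flow of an inviscid incompressible fluid. {\em Phys. Rev. Lett.}, 66:2204--2206, 1991.

\bibitem{Gebauer} B. Gebauer. Localized potentials in electrical impedance tomography. {\em Inverse Probl. Imaging}, 2:251--269, 2008.

\bibitem{Hayes} W. D. Hayes. On hypersonic similitude. {\em Quart. Appl. Math.}, 5:105--106, 1947.

\bibitem{HLW} H. Heck, X. Li, and J.-N. Wang. Identification of viscosity in an incompressible fluid. {\em Indiana Univ. Math. J.}, 56:2489--2510, 2007.

\bibitem{IY} O. Yu. Imanuvilov and M. Yamamoto. Global uniqueness in inverse boundary value problems for the Navier--Stokes equations and Lam\'e system in two dimensions. {\em Inverse Problems}, 31:035004, 2015.

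\bibitem{JK} D. S. Jerison and C. E. Kenig. The Neumann problem on Lipschitz domains. {\em Bull. Amer. Math. Soc.}, 4:203--207, 1981.

\bibitem{JWWY} Y. Jia, C. Wu, H. Wu, and J. Yang. Recovering discontinuous viscosity coefficients for inverse Stokes problems by boundary measurements. arXiv:2511.18812.

\bibitem{Kato} T. Kato. Remarks on zero viscosity limit for nonstationary Navier--Stokes flows with boundary. In {\em Seminar on Nonlinear Partial Differential Equations}, pages 85--98. Springer, 1984.

\bibitem{Kian} Y. Kian. Lipschitz and H\"older stable determination of nonlinear terms for elliptic equations. arXiv:2203.02918.

\bibitem{KOZ} Y. Kian, L. Oksanen, and Z. Zhao. Inverse problem for the geometric Navier--Stokes equations. arXiv:2602.08644.

\bibitem{KV} R. Kohn and M. Vogelius. Determining conductivity by boundary measurements. {\em Comm. Pure Appl. Math.}, 37:289--298, 1984.

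\bibitem{LUW} R.-Y. Lai, G. Uhlmann, and J.-N. Wang. Inverse boundary value problem for the Stokes and the Navier--Stokes equations in the plane. {\em Arch. Ration. Mech. Anal.}, 215:811--829, 2015.

\bibitem{LLLS} M. Lassas, T. Liimatainen, Y.-H. Lin, and M. Salo. Inverse problems for elliptic equations with power type nonlinearities. {\em J. Math. Pures Appl.}, 145:44--82, 2021.

\bibitem{LW} X. Li and J.-N. Wang. Determination of viscosity in the stationary Navier--Stokes equations. {\em J. Differential Equations}, 242:24--39, 2007.

\bibitem{LH} A. Lifschitz and E. Hameiri. Local stability conditions in fluid dynamics. {\em Phys. Fluids A}, 3:2644--2651, 1991.

\bibitem{Liu} G. Liu. Determining the viscosity from the boundary information for incompressible fluid. arXiv:2006.04310.

\bibitem{Mandache} N. Mandache. Exponential instability in an inverse problem for the Schr\"odinger equation. {\em Inverse Problems}, 17:1435--1444, 2001.

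\bibitem{MvH} V. V. Meleshko and G. J. F. van Heijst. On Chaplygin's investigations of two-dimensional vortex structures in an inviscid fluid. {\em J. Fluid Mech.}, 272:157--182, 1994.

\bibitem{MunkPrim} M. Munk and R. Prim. On the multiplicity of steady gas flows having the same streamline pattern. {\em Proc. Natl. Acad. Sci. USA}, 33:137--141, 1947.

\bibitem{OpenAI} OpenAI. Nonuniqueness for bounded measurable scalar conductivities in three dimensions. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem{QFX} D. Qiu, S.-R. Fu, and X. Xu. Determination of a spatially varying viscosity coefficient in the Kelvin--Voigt equation. arXiv:2612.04088.

\bibitem{Rondi} L. Rondi. A remark on a paper by Alessandrini and Vessella. {\em Adv. in Appl. Math.}, 36:67--69, 2006.

\bibitem{Stein} E. M. Stein. {\em Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}. Princeton University Press, 1993.

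\bibitem{SU} J. Sylvester and G. Uhlmann. Inverse boundary value problems at the boundary---continuous dependence. {\em Comm. Pure Appl. Math.}, 41:197--219, 1988.

\bibitem{Temam} R. Temam. {\em Navier--Stokes Equations: Theory and Numerical Analysis}. North-Holland, 1984.

\end{thebibliography}

\end{document}
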